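# Reliability from Channel Resolvability: Reed–Muller Codes Achieve the Holevo Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Reed–Muller codes over quantum channels by treating reliability as a problem of channel resolvability. Rather than building a measurement that decodes, we show that the dual code, whose rate lies just above the resolvability of a complementary channel, makes the output of that channel nearly a product state. A decoder then follows from Uhlmann's theorem.

We prove that Reed–Muller codes achieve the Holevo capacity of every binary-input symmetric classical-quantum channel with vanishing block error probability. This settles a problem left open by Mandal and Pfister, who could decode $2^{o(\sqrt{\log n})}$ of the $n$ code bits. The error probability decays exponentially in the minimum distance, which is the best possible order. The proof works over every prime field and extends to asymmetric channels through cosets. It also shows that quantum Reed–Muller codes achieve the symmetric coherent information of every quantum channel with prime input dimension, without entanglement assistance.

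## I. Introduction

The capacity of a channel with classical inputs and quantum outputs is its maximal Holevo information [2], [3]. The standard proof uses random codes, and little is known about the classical algebraic families. Reed–Muller codes are the natural test case, since they achieve capacity on all classical binary symmetric-output channels [4]–[6]. Mandal and Pfister [8] showed that each individual code bit can also be recovered below the Holevo capacity, and they left the recovery of the whole codeword open. Two obstacles stand in the way:

1. the classical proofs need a very fast decay of the bit error probability, which they obtain from properties of Boolean decoding functions;
2. they then estimate all $n$ bits from one channel output and consult that output again to choose among nearby codewords, whereas a quantum output is disturbed by each measurement.

Bloch and Laneman [1], following Csiszár [10] and Hayashi [11], faced a comparable limitation for the wiretap channel. They showed that arguments based on decoding a sub-code can fall short of strong secrecy. They obtained it by asking instead that the sub-code *simulate an output distribution*, in the sense of channel resolvability [9]. We make the same substitution in a problem with no eavesdropper.

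### A. Motivating Examples

Two small cases show how a statement about decoding becomes a statement about output statistics.

**Example 1 (One bit).** A uniform bit $x$ is sent as a pure state $\varphi_x$, with $\langle\varphi_0|\varphi_1\rangle=1-2\epsilon\ge0$. Describe the transmission by the vector $(|0\rangle\varphi_0+|1\rangle\varphi_1)/\sqrt2$. The first register, which the receiver does not hold, is in the state $(1-\epsilon)|+\rangle\langle+|+\epsilon|-\rangle\langle-|$. A phase flip exchanges $|+\rangle$ and $|-\rangle$, so this register is the output of a binary symmetric channel whose input is the phase flip. The receiver decodes perfectly exactly when this output is uniform.

**Example 2 (Repetition code).** If the bit is repeated $n$ times, the two received states have overlap $(1-2\epsilon)^n$. Now send a uniform word of the dual code, the even-weight code, through the binary symmetric channel of Example 1. The $\ell_1$ distance between its output and the uniform distribution is also $(1-2\epsilon)^n$.

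In both cases, reliability is controlled by how well the dual code simulates a product output. For mixed states the second channel is in general quantum, so we need a resolvability theorem for noncommuting outputs.

### B. Related Work

Reed–Muller codes were shown to achieve capacity on erasure channels by Kudekar *et al.* [4]. For classical symmetric channels, Reeves and Pfister treated the bit error [5] and Abbe and Sandon the block error [6]. There are extensions to symbol errors over larger fields [16] and to finite-state channels [17]. On the binary symmetric channel, the sharp threshold of Tillich and Zémor [21] turns vanishing block error into exponential decay in the minimum distance.

For classical-quantum channels, polar codes achieve the symmetric Holevo information [20]. The closest result for Reed–Muller codes is [8], which bounds the bit error at length $2^m$ by $e^{-c\sqrt m}$. As noted there, the smoothing bounds of Pathegama and Barg [15] imply vanishing block error on pure-state channels, at rates bounded away from capacity. Quantum Reed–Muller codes have been analyzed on erasure and Pauli channels [18], [19], where decoding reduces to a classical problem.

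Several of our tools are borrowed. The passage between output approximation and decoding is due to Devetak [12] and to Renes and Boileau [13], [14]. Averaging over nested subcodes comes from [5], [6], its combination with hypercontractivity from [7], and its first quantum version from [8]. We count light codewords by the method of Kaufman, Lovett, and Porat [22]. Restoring a product state with a low-degree polynomial follows [23], [24].

### C. Summary of Results

- Reed–Muller codes over a prime field achieve the resolvability of every symmetric classical-quantum channel (Theorem 1). The main new device is to append a nearly useless pure state to the output. This yields both a hypercontractive inequality for operators and a strict contraction, which address the two obstacles above.
- They achieve the Holevo capacity of every such channel with block error probability $e^{-\Theta(d)}$, where $d=n^{1/2+o(1)}$ is the minimum distance (Theorem 2). With a coset and an input mapping, they approach the Holevo capacity of any channel with finitely many inputs (Corollary 1).
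- Their syndromes compress any source over a prime field at the optimal rate when the decoder has quantum side information (Corollary 2).
- Quantum Reed–Muller codes achieve the symmetric coherent information of every channel with prime input dimension (Theorem 3).

### D. Outline

Sections II and III fix notation and recall basic facts. Section IV reduces reliability to resolvability. Section V proves the resolvability theorem from four lemmas, and Section VI derives the coding theorems. Section VII concludes. The lemmas are proved in the appendices.

## II. Notation

Fix a prime $p$ and let $\omega=e^{2\pi i/p}$. Rates, entropies $\mathbb H$, mutual informations $\mathbb I$, and relative entropies $\mathbb D$ are in base $p$. The Hamming weight of $u$ is $|u|$, and $d(\mathcal C)$ is the minimum distance of a code $\mathcal C$.

Hilbert spaces are finite-dimensional, and identity factors are omitted. We write $\|\cdot\|$ for the vector or operator norm, $\|\cdot\|_1$ for the trace norm, and $F(\tau,\tau')=\|\sqrt\tau\sqrt{\tau'}\|_1$ for the fidelity. A *contraction* is an operator of norm at most one. A state $\tau$ defines the semi-inner product
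$$\langle A,A'\rangle_\tau=\operatorname{tr}\big(\tau^{1/2}A^\dagger\tau^{1/2}A'\big).$$
Its seminorm satisfies $\|A\|_\tau\le\|A\|$ by Hölder's inequality. On $n$ systems we abbreviate $\|\cdot\|_{\tau^{\otimes n}}$ to $\|\cdot\|_\tau$. Implied constants may depend on $p$, the channel, and the limiting rates.

## III. Preliminaries: Symmetric Channels and Reed–Muller Codes

**Definition 1.** A *symmetric channel* $(\rho,U)$ consists of a state $\rho$ and a unitary $U$ on a space $B$, with $U^p=I$. It maps $x\in\mathbb F_p$ to $\rho_x=U^x\rho U^{-x}$. Its average output and its Holevo capacity are
$$\sigma=\frac1p\sum_x\rho_x,\qquad \chi=\mathbb H(\sigma)-\mathbb H(\rho).$$

For $p=2$ this is the class considered in [8]. For $x\in\mathbb F_p^n$, let $U^x=\bigotimes_jU^{x_j}$.

**Definition 2.** The output of a linear code $\mathcal C\subseteq\mathbb F_p^n$ and its *resolvability error* are
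$$\rho_{\mathcal C}=\frac1{|\mathcal C|}\sum_{c\in\mathcal C}U^c\rho^{\otimes n}U^{-c},\qquad \mathbb V(\mathcal C)=\|\rho_{\mathcal C}-\sigma^{\otimes n}\|_1 .$$

An operator $M$ on $B^{\otimes n}$ has *frequency* $u\in\mathbb F_p^n$ if $U^{-x}MU^x=\omega^{u\cdot x}M$ for all $x$. Every $M$ is the sum of its frequency components
$$M_u=p^{-n}\sum_x\omega^{-u\cdot x}U^{-x}MU^x .$$
These satisfy $\|M_u\|\le\|M\|$. They are orthogonal for $\langle\cdot,\cdot\rangle_\sigma$, because $\sigma$ commutes with $U$. We call $M$ *$\mathcal C$-invariant* if it commutes with $U^c$ for all $c\in\mathcal C$. Equivalently, $M_u=0$ for all $u\notin\mathcal C^\perp$.

The code $\mathrm{RM}(r,m)$ has length $n=p^m$ and consists of the evaluations on $\mathbb F_p^m$ of the polynomials of degree at most $r$. We use the following standard facts [25].

1. It is invariant under invertible affine maps of $\mathbb F_p^m$, and its dual is $\mathrm{RM}((p-1)m-r-1,m)$.
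2. If $a=\lfloor r/(p-1)\rfloor$, its minimum distance lies between $p^{m-a-1}$ and $p^{m-a}$.
3. The indicator of a subspace of codimension $j$ has degree $j(p-1)$. Hence a word of $\mathrm{RM}(r-j(p-1),m-j)$ on that subspace, extended by zero, belongs to $\mathrm{RM}(r,m)$.
4. Its rate is $\mathbb P[D_1+\dots+D_m\le r]$, where the $D_i$ are independent and uniform on $\{0,\dots,p-1\}$.

A *Reed–Muller sequence of rate $R\in(0,1)$* is a sequence $\mathrm{RM}(r_m,m)$ whose rates tend to $R$. By the central limit theorem, this means that $(r_m-(p-1)m/2)/\sqrt m$ has a finite limit $z$, and $R$ is a continuous increasing function of $z$. Such sequences exist for every $R$. The duals form a sequence of rate $1-R$, and both minimum distances are $p^{m/2+O(\sqrt m)}$. We usually suppress the index $m$.

## IV. Reliability from Channel Resolvability

We first put Examples 1 and 2 in general form. A *source* consists of a random variable $X\sim P$ on $\mathbb F_p$ and a system $B$ that is in state $W_x$ when $X=x$. Choose purifications $\varphi_x\in B\otimes E$ of the states $W_x$, and set
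$$\psi=\sum_x\sqrt{P(x)}\,|x\rangle_A\,\varphi_x .$$
Let $\mathsf Z|x\rangle=\omega^x|x\rangle$. The *complementary channel* is the symmetric channel $(\psi^{AE},\mathsf Z_A)$. Its average output is $\sum_xP(x)|x\rangle\langle x|\otimes\varphi_x^E$. Since $\psi$ and the $\varphi_x$ are pure, its Holevo capacity is
$$\mathbb H(XE)-\mathbb H(\psi^{AE})=\mathbb H(XB)-\mathbb H(B)=\mathbb H(X|B).\tag{1}$$

The following is a form of the duality in [13], [14]. We include its short proof.

**Proposition 1.** *For every linear code $\mathcal C$, the sequence $X^n$ can be recovered from $B^n$ and the coset $X^n+\mathcal C$ with error probability at most $\mathbb V(\mathcal C^\perp)$, computed for the complementary channel.*

*Proof.* Averaging $\mathsf Z^u|x\rangle\langle y|\mathsf Z^{-u}$ over $u\in\mathcal C^\perp$ preserves $|x\rangle\langle y|$ if $x-y\in\mathcal C$ and gives zero otherwise. Therefore
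$$\Psi_1=\sum_x\sqrt{P^n(x)}\,|x\rangle_A|x+\mathcal C\rangle_S\,\varphi_x$$
purifies $\rho_{\mathcal C^\perp}$. The vector $\Psi_2$, obtained by adding a register $|x\rangle_{\hat X}$ to each term, purifies $\sigma^{\otimes n}$. By Lemma 5(a) in Appendix A, some isometry $SB^n\to\hat XSB^n$ maps $\Psi_1$ to a vector whose overlap with $\Psi_2$ is at least $1-\mathbb V(\mathcal C^\perp)/2$.

The decoder applies this isometry and measures $\hat X$. Its success probability is the expectation of the projector $\sum_x|x\rangle\langle x|_A\otimes|x\rangle\langle x|_{\hat X}$, whose range contains $\Psi_2$. It is therefore at least $(1-\mathbb V(\mathcal C^\perp)/2)^2\ge1-\mathbb V(\mathcal C^\perp)$. ∎

## V. Channel Resolvability of Reed–Muller Codes over Quantum Channels

**Theorem 1.** *Let $(\rho,U)$ be a symmetric channel, and let $\mathcal C$ run through a Reed–Muller sequence of rate $R\in(\chi,1)$. There exists $\alpha>0$ such that, for $m$ large enough,*
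$$\mathbb V(\mathcal C)\le e^{-\alpha\,d(\mathcal C^\perp)} .$$

*Proof.* We use four lemmas, proved in Appendices B–E. The first replaces the channel with a slightly better one, whose quantities carry a tilde.

**Lemma 1 (Enhanced channel).** *There exist a symmetric channel $(\tilde\rho,\tilde U)$ on a space $\tilde B$ with $\tilde\chi<R$, a purification $\phi\in\tilde B\otimes E$ of $\tilde\rho$, a unital completely positive map $\mathcal D$ from operators on $B$ to operators on $\tilde B$, and $\lambda\in(0,1)$, such that:*

*(a) every vector of $\tilde B\otimes E$ equals $G\phi$ for some operator $G$ on $\tilde B$ that commutes with $\tilde U$;*

*(b) $\mathcal D$ preserves frequencies, and $\operatorname{tr}\tilde\rho\,\mathcal D(A)=\operatorname{tr}\rho A$ for all $A$;*

*(c) for every $n$ and every $M$ of frequency $u\in\mathbb F_p^n$,*
$$\|\mathcal D^{\otimes n}(M)\|\le\lambda^{|u|}\|M\|,\qquad \|\mathcal D^{\otimes n}(M)\|_{\tilde\sigma}\le\lambda^{|u|}\|M\|_\sigma .$$

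**Lemma 2 (Weak resolvability).** *There exists $\gamma>0$ such that, for $m$ large enough,*
$$F(\tilde\rho_{\mathcal C},\tilde\sigma^{\otimes n})\ge\exp\big(-n\,m^{-\gamma\sqrt m}\big).$$

**Lemma 3 (Change of reference state).** *Suppose $F(\tilde\rho_{\mathcal C},\tilde\sigma^{\otimes n})\ge e^{-t}$ with $1\le t\le n$. Then there is a vector $v$ with $\|v-\phi^{\otimes n}\|\le e^{-t}$ such that every $\mathcal C$-invariant operator $A$ on $\tilde B^{\otimes n}$ satisfies*
$$|\langle v|A|v\rangle|\le\Lambda^2\|A\|_{\tilde\sigma},\qquad \Lambda=e^t(3pn)^{\kappa\sqrt{nt}},$$
*where $\kappa$ is an absolute constant.*

**Lemma 4 (Light dual codewords).** *Let $w_0=n\,p^{-\lceil\sqrt m(\ln m)^{3/4}\rceil}$. For $m$ large enough,*
$$\sum_{u\in\mathcal C^\perp:\ 0<|u|\le w_0}\lambda^{|u|}\le\lambda^{d(\mathcal C^\perp)/2}.$$

Write $d=d(\mathcal C^\perp)$ and $\Phi=\phi^{\otimes n}$. The operator $M=\operatorname{sign}(\rho_{\mathcal C}-\sigma^{\otimes n})$ is a $\mathcal C$-invariant contraction. We have $\operatorname{tr}\rho_{\mathcal C}M=\operatorname{tr}\rho^{\otimes n}M$ and $\operatorname{tr}\sigma^{\otimes n}M=\operatorname{tr}\rho^{\otimes n}M_0$. Lemma 1(b) then gives
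$$\mathbb V(\mathcal C)=\langle\Phi|A_{\rm lo}|\Phi\rangle+\langle\Phi|A_{\rm hi}|\Phi\rangle,\tag{2}$$
where
$$A_{\rm lo}=\sum_{0<|u|\le w_0}\mathcal D^{\otimes n}(M_u),\qquad A_{\rm hi}=\sum_{|u|>w_0}\mathcal D^{\otimes n}(M_u),$$
and both sums run over $u\in\mathcal C^\perp$.

Lemmas 1(c) and 4 give $\|A_{\rm lo}\|\le\lambda^{d/2}$. The operator $A_{\rm hi}=\mathcal D^{\otimes n}(M-M_0)-A_{\rm lo}$ is $\mathcal C$-invariant. Its norm is at most $3$, since a unital completely positive map does not increase the operator norm. By Lemma 1(c) and the orthogonality of distinct frequencies,
$$\|A_{\rm hi}\|_{\tilde\sigma}\le\lambda^{w_0}\|M\|_\sigma\le\lambda^{w_0}.$$

By Lemma 2, we may apply Lemma 3 with $t=n\,m^{-\gamma\sqrt m}$. Replacing $\Phi$ with $v$ in the last term of (2) changes it by at most $3e^{-t}(2+e^{-t})\le9e^{-t}$. Hence
$$\mathbb V(\mathcal C)\le\lambda^{d/2}+9e^{-t}+\Lambda^2\lambda^{w_0}.$$
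Now $\ln\Lambda=O(n\,m^{1-\gamma\sqrt m/2})=o(w_0)$. Both $t$ and $w_0$ are $n^{1-o(1)}$, while $d=n^{1/2+o(1)}$. Thus $\mathbb V(\mathcal C)\le2\lambda^{d/2}$ for large $m$, which proves the theorem. ∎

Lemma 2 is comparable to weak secrecy in [1]: it controls a divergence per symbol and still allows the two states to be nearly orthogonal. The other lemmas turn it into a bound on the trace distance. The extra factor $\ln m$ in the exponent of $m^{-\gamma\sqrt m}$ is essential here. A decay of the form $e^{-c\sqrt m}$, as in [8], would not give $\ln\Lambda=o(w_0)$.

## VI. Applications

### A. Classical-Quantum Channels

Let $x\mapsto W_x$ be any channel with inputs in $\mathbb F_p$, and let $\chi=\mathbb I(X;B)$ for uniform $X$. For a set of codewords, $\mathbb P_e$ denotes the average block error probability of the best measurement.

**Theorem 2.** *Let $\mathcal C$ run through a Reed–Muller sequence of rate $R\in(0,\chi)$. There exists $\alpha>0$ such that, for $m$ large enough, some coset of $\mathcal C$ has $\mathbb P_e\le e^{-\alpha d(\mathcal C)}$. If the channel is symmetric, then*
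$$\mathbb P_e(\mathcal C)\le e^{-\alpha\,d(\mathcal C)}.$$
*If it is symmetric and $\chi<1$, then also $\mathbb P_e(\mathcal C)\ge e^{-\alpha'd(\mathcal C)}$ for some constant $\alpha'$.*

*Proof.* By (1), the complementary channel has Holevo capacity $1-\chi$, which is below the limiting rate $1-R$ of $\mathcal C^\perp$. Theorem 1 gives $\mathbb V(\mathcal C^\perp)\le e^{-\alpha d(\mathcal C)}$. Given its coset, $X^n$ is a uniform word of that coset. Proposition 1 therefore bounds the average of $\mathbb P_e$ over all cosets. For a symmetric channel, the outputs of $\mathcal C+b$ are those of $\mathcal C$ conjugated by $U^b$, so all cosets have the same error probability.

For the lower bound, $\chi<1$ implies $f=F(W_0,W_s)>0$ for some $s\ne0$. Let $a$ be $s$ times the indicator of a subspace of codimension $\lfloor r/(p-1)\rfloor$. Then $a\in\mathcal C$ and $|a|\le p\,d(\mathcal C)$. The outputs for $c$ and $c+a$ have fidelity $f^{|a|}$. By Lemma 5(a), their two error probabilities sum to at least $1-\sqrt{1-f^{2|a|}}\ge f^{2|a|}/2$ under any measurement. Averaging over $c$ gives $\mathbb P_e(\mathcal C)\ge f^{2p\,d(\mathcal C)}/4$. ∎

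The symmetric case with $p=2$ answers the question of [8]. Larger primes allow nonuniform inputs.

**Corollary 1.** *Consider a classical-quantum channel with a finite input alphabet $\mathcal X$, and a positive rate, in bits, below its Holevo capacity. There are a prime $p$ and a map $g:\mathbb F_p\to\mathcal X$ such that cosets of Reed–Muller codes over $\mathbb F_p$, sent through $g$ symbol by symbol, achieve that rate with block error probability at most $\exp(-n^{1/2-o(1)})$.*

*Proof.* For large $p$, the image of the uniform distribution under a suitable $g$ is arbitrarily close to an optimal input distribution. The Holevo information is continuous, so it suffices to apply Theorem 2 to $x\mapsto W_{g(x)}$. ∎

### B. Compression with Quantum Side Information

**Corollary 2.** *Let $(X,B)$ be any source over $\mathbb F_p$, and let $\mathcal C$ run through a Reed–Muller sequence of rate $R$ with $1-R>\mathbb H(X|B)$. Then $X^n$ can be recovered from its syndrome and $B^n$ with error probability $e^{-\Omega(d(\mathcal C))}$.*

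*Proof.* Combine (1), Proposition 1, and Theorem 1 applied to $\mathcal C^\perp$. ∎

### C. Quantum Reed–Muller Codes

Consider a quantum channel with input space $\mathbb C^p$ and isometric extension $|x\rangle\mapsto\varphi_x\in B\otimes E$. For uniform $X$, its *symmetric coherent information* is
$$\mathbb H(B)-\mathbb H(E)=\mathbb I(X;B)-\mathbb I(X;E).$$
Let $\mathsf X|x\rangle=|x+1\rangle$. For Reed–Muller codes $\mathcal C_2\subseteq\mathcal C_1$, the operators $\mathsf X^a\mathsf Z^u$ with $a\in\mathcal C_2$ and $u\in\mathcal C_1^\perp$ form an abelian group $\mathcal S$. Each of its joint eigenspaces has dimension $|\mathcal C_1|/|\mathcal C_2|$ and is a *quantum Reed–Muller code*.

**Theorem 3.** *Let $\mathcal C_1$ and $\mathcal C_2$ run through Reed–Muller sequences whose rates satisfy*
$$\mathbb I(X;E)<R_2<R_1<\mathbb I(X;B),$$
*and let $d=\min\{d(\mathcal C_1),d(\mathcal C_2^\perp)\}$. For $m$ large enough, some joint eigenspace of $\mathcal S$ can be decoded with entanglement fidelity $1-e^{-\Omega(d)}$. Hence quantum Reed–Muller codes achieve every positive rate below the symmetric coherent information.*

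*Proof.* The vector $\psi=p^{-1/2}\sum_x|x\rangle_A\varphi_x$ results from sending half of a maximally entangled state through the channel. We apply Theorem 1 twice.

- The channel $(\psi^{AE},\mathsf Z_A)$ has capacity $\mathbb H(X|B)<1-R_1$ by (1). Its average output is $\bar\psi=\frac1p\sum_x|x\rangle\langle x|\otimes\varphi_x^E$. We use the code $\mathcal C_1^\perp$.
- The channel $(\bar\psi,\mathsf X_A)$ has capacity $\mathbb I(X;E)<R_2$. Its average output is $(I/p)\otimes\psi^E$. We use the code $\mathcal C_2$.

The two averages performed in succession amount to the average over $\mathcal S$. This is the map $\tau\mapsto\sum_s\Pi_s\tau\Pi_s$, where the $\Pi_s$ project onto the joint eigenspaces. Averaging does not increase the trace norm, so the triangle inequality gives
$$\sum_s\Big\|\Pi_s(\psi^{AE})^{\otimes n}\Pi_s-p^{-n}\Pi_s\otimes(\psi^E)^{\otimes n}\Big\|_1\le\varepsilon=e^{-\Omega(d)}.$$
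Both operators in term $s$ have trace $p^{-n}\operatorname{tr}\Pi_s$. For some $s$, their normalized versions are therefore within trace norm $\varepsilon$.

The normalized vector $\Pi_s\psi^{\otimes n}$ is the channel output for a maximally entangled state between the ranges of $\Pi_s$ and of its complex conjugate. The latter range is again a joint eigenspace of $\mathcal S$, because $\mathcal S$ is closed under complex conjugation. We take it as the code.

The normalized second operator is purified by the same maximally entangled state, tensored with a purification of $(\psi^E)^{\otimes n}$. By Lemma 5(a), an isometry on $B^n$ produces this vector with overlap at least $1-\varepsilon/2$. The entanglement fidelity is thus at least $1-\varepsilon$. ∎

## VII. Conclusion

One resolvability theorem gives block error guarantees for Reed–Muller codes in classical communication, compression, and quantum communication. As with secrecy in [1], analyzing output statistics avoids the step at which a decoding argument stalls.

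The decoders come from Uhlmann's theorem, and we make no claim about their complexity. The coset for an asymmetric channel and the eigenspace in Theorem 3 are obtained by averaging. Our proof also uses the primality of $p$ and the nesting of Reed–Muller codes, so it does not cover extension fields or general doubly transitive codes.

## Appendix A: Supporting Lemmas

**Lemma 5 (Standard quantum inequalities).**

*(a) (Uhlmann; Fuchs–van de Graaf; see [26].) Let $\Psi,\Psi'$ purify $\tau,\tau'$, the second purifying system being at least as large as the first. Some isometry between the purifying systems makes their overlap equal to $F=F(\tau,\tau')$. Moreover,*
$$1-F\le\tfrac12\|\tau-\tau'\|_1\le\sqrt{1-F^2},\qquad F^2\ge p^{-\mathbb D(\tau\|\tau')}.$$

*(b) (Barnum–Knill [27].) Equiprobable states $\tau_x$, $x\in\mathbb F_p$, can be distinguished with error probability at most $\frac1p\sum_{x\ne y}F(\tau_x,\tau_y)$.*

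*(c) (Alicki–Fannes–Winter [28].) If two states on $XB$ with $\dim X=p$ satisfy $\frac12\|\tau-\tau'\|_1\le\eta\le1$, their conditional entropies $\mathbb H(X|B)$ differ by at most $2\eta+(1+\eta)h\big(\frac{\eta}{1+\eta}\big)$, where $h$ is the binary entropy.*

*(d) (Uhlmann; Petz [29].) For a quantum channel $\mathcal N$ with adjoint $\mathcal N^\dagger$, we have $\|\mathcal N^\dagger(A)\|_\tau\le\|A\|_{\mathcal N(\tau)}$.*

**Lemma 6 (Hypercontractivity [30, Ch. 10]).** *Let $f$ be a real multilinear polynomial of degree at most $k$ in independent variables, each of whose values has probability at least $1/3$. Then $\mathbb E[f^4]\le27^k\,\mathbb E[f^2]^2$.*

**Lemma 7 (Approximating polynomial [23]).** *There is an absolute constant $\kappa$ such that, for $1\le t\le n$, some real polynomial $q$ of degree at most $\min(n,\kappa\sqrt{nt})$ satisfies $q(0)=1$ and $|q(i)|\le e^{-2t}$ for $i=1,\dots,n$.*

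## Appendix B: Proof of Lemma 1

Fix $\delta\in(0,1)$. In a space with orthonormal basis $\{|k\rangle:k\in\mathbb F_p\cup\{*\}\}$, define
$$\theta_x=\sqrt{1-\delta}\,|*\rangle+\sqrt\delta\,|x\rangle,\qquad x\in\mathbb F_p .$$
These vectors are linearly independent, and their span $\Theta$ does not contain $|*\rangle$. Let $U_\Theta$ be the unitary on $\Theta$ that maps $\theta_x$ to $\theta_{x+1}$. Set
$$\tilde B=B\otimes\Theta,\qquad\tilde\rho=\rho\otimes|\theta_0\rangle\langle\theta_0|,\qquad\tilde U=U\otimes U_\Theta .$$
By subadditivity, $\tilde\chi\le\chi+\mathbb H\big(\frac1p\sum_x|\theta_x\rangle\langle\theta_x|\big)$. The last term vanishes as $\delta\to0$, so we can choose $\delta$ with $\tilde\chi<R$.

*Part (a).* Write $\rho=\sum_i|b_i\rangle\langle b_i|$ with nonzero orthogonal vectors $b_i$, and let $E$ have basis $\{|i\rangle\}$. Put $\phi=\sum_ib_i\otimes\theta_0\otimes|i\rangle$. The vectors $\tilde U^x(b_i\otimes\theta_0)=U^xb_i\otimes\theta_x$, indexed by $(x,i)$, are linearly independent.

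Given $g=\sum_ig_i\otimes|i\rangle$, let $G$ map $\tilde U^x(b_i\otimes\theta_0)$ to $\tilde U^xg_i$ and vanish on the orthogonal complement of these vectors. That complement is $\tilde U$-invariant. Hence $G$ commutes with $\tilde U$, and $G\phi=g$.

*Part (b).* Let $Q_k$ be the compression of $|k\rangle\langle k|$ to $\Theta$. The $Q_k$ form a measurement, and $\|Q_*\|<1$ because $|*\rangle\notin\Theta$. Define
$$\mathcal D(A)=\sum_k\mathcal E_k(A)\otimes Q_k,\qquad \mathcal E_*(A)=A,\qquad\mathcal E_x(A)=\operatorname{tr}(\rho_xA)\,I .$$
This map is unital and completely positive. On $\theta_0$, the measurement returns $*$ or $0$, so $\operatorname{tr}\tilde\rho\,\mathcal D(A)=\operatorname{tr}\rho A$. Since $U_\Theta$ commutes with $Q_*$ and $U_\Theta^{-1}Q_xU_\Theta=Q_{x-1}$, we have $\tilde U^{-1}\mathcal D(A)\tilde U=\mathcal D(U^{-1}AU)$. Thus $\mathcal D$ preserves frequencies.

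*Part (c).* For $u\in\mathbb F_p$, let $\Delta_u=\frac1p\sum_x\omega^{-ux}\rho_x$. If $A$ has frequency $u$, then
$$\operatorname{tr}\rho_xA=\omega^{ux}\operatorname{tr}\Delta_uA.\tag{3}$$
We claim that $\zeta=\max_{u\ne0}\|\Delta_u\|_1<1$. Otherwise, for some $u\ne0$, a unitary $A$ satisfies $\operatorname{tr}\Delta_uA=1$. This forces $\operatorname{tr}\rho_xA=\omega^{ux}$ for every $x$, so $\rho_x$ is supported in the $\omega^{ux}$-eigenspace of $A$. These eigenvalues are distinct because $p$ is prime. The outputs are then orthogonal, which contradicts $\chi<1$.

For positive operators $Q_k$ and operators $A_k$ with $\|A_k\|\le a_k$, the Cauchy–Schwarz inequality gives
$$\Big\|\sum_kA_k\otimes Q_k\Big\|\le\Big\|\sum_ka_kQ_k\Big\|.\tag{4}$$
Indeed, $|\langle y|A_k\otimes Q_k|y'\rangle|\le a_k\|Q_k^{1/2}y\|\,\|Q_k^{1/2}y'\|$ for all vectors $y,y'$.

Let $M$ have frequency $u\in\mathbb F_p^n$. By (3), applying $\mathcal E_x$ at a position $j$ with $u_j\ne0$ amounts, up to a phase, to a partial trace against $\Delta_{u_j}$. This multiplies the operator norm by at most $\zeta$. In all other cases, $\mathcal E_k$ does not increase the norm. Applying (4) to the product measurement yields
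$$\|\mathcal D^{\otimes n}(M)\|\le\lambda_1^{|u|}\|M\|,\qquad\lambda_1=\|Q_*+\zeta(I-Q_*)\|<1.$$

For the second bound, let $\mathcal N$ measure $\Theta$, keep $B$ if the outcome is $*$, and keep only the outcome otherwise. Then
$$\mathcal N(\tilde\sigma)=(1-\delta)\sigma\oplus\tfrac\delta pI,\qquad \mathcal D(A)=\mathcal N^\dagger\big(A\oplus\operatorname{diag}_x(\operatorname{tr}\rho_xA)\big).$$
For a single-system operator $A$ of frequency $u$, Lemma 5(d) and (3) give
$$\|\mathcal D(A)\|_{\tilde\sigma}^2\le(1-\delta)\|A\|_\sigma^2+\delta\,|\operatorname{tr}\Delta_uA|^2 .$$
Let $Y=\sigma^{-1/2}\Delta_u\sigma^{-1/2}$, with the inverse taken on the support. The positive operators $\sigma^{-1/2}\rho_x\sigma^{-1/2}/p$ sum to a projector, so $\|Y\|\le1$ by (4). Therefore
$$|\operatorname{tr}\Delta_uA|^2\le\|Y\|_\sigma^2\|A\|_\sigma^2=\operatorname{tr}(Y^\dagger\Delta_u)\,\|A\|_\sigma^2\le\|\Delta_u\|_1\|A\|_\sigma^2 .$$
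Thus $\mathcal D$ has norm at most $1$ on frequency zero, and at most $\lambda_2=\sqrt{1-\delta+\delta\zeta}<1$ on the other frequencies. After quotienting by null vectors, these are maps between Hilbert spaces, so their norms multiply under tensor products. Take $\lambda=\max(\lambda_1,\lambda_2)$. ∎

## Appendix C: Proof of Lemma 2

Only the enhanced channel appears here, so we drop the tildes. We show that the outputs at the nonzero points of $\mathbb F_p^m$ reveal very little about the code symbol at the origin.

### A. Shift operators

For a Reed–Muller code $\mathcal C$ on $\mathbb F_p^m$, let $J=\mathbb F_p^m\setminus\{0\}$, $\mathcal K=B\otimes E$, and $\Phi=\phi^{\otimes J}$. In this appendix, $U^c$ acts only on the positions in $J$. Let $\tau_x$ be the state of $B^J$ when a uniform codeword with $c_0=x$ is sent.

Fix $s\in\mathbb F_p\setminus\{0\}$. A *shift operator for $\mathcal C$* is an operator on $\mathcal K^{\otimes J}$ of the form
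$$L=\sum_{c\in\mathcal C:\ c_0=s}U^c\otimes A_c,$$
with arbitrary operators $A_c$ on $E^J$. Its *cost* is
$$\varepsilon(L)=\|(I-L)\Phi\|^2+\|(I-L^\dagger)\Phi\|^2 .$$
Shift operators form a vector space. By linearity of $\mathcal C$, this space contains $L(L^\dagger L)^i$ and $L^{p+1}$ whenever it contains $L$.

**Lemma 8.** *Shift operators have the following properties.*

*(a) Every shift operator satisfies $\|\tau_0-\tau_s\|_1\le\sqrt{2\varepsilon(L)}$.*

*(b) Some shift operator is a contraction with $\langle\Phi|L|\Phi\rangle=F(\tau_0,\tau_s)$.*

*(c) Every shift operator can be replaced by one that is a contraction and has no larger cost.*

*Proof.* Let $\mathcal C^0=\{c\in\mathcal C:c_0=0\}$.

(a) The operator $M=\operatorname{sign}(\tau_0-\tau_s)$ is $\mathcal C^0$-invariant. Hence $M'=U^{-c}MU^c$ is the same for all $c\in\mathcal C$ with $c_0=s$, and $ML=LM'$. It follows that
$$\|\tau_0-\tau_s\|_1=\langle\Phi|M-M'|\Phi\rangle=\langle\Phi|M(I-L)-(I-L)M'|\Phi\rangle\le\sqrt{2\varepsilon(L)}.$$

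(b) Define the isometry $Ty=|\mathcal C^0|^{-1/2}\sum_{c\in\mathcal C^0}|c\rangle\otimes U^cy$, and fix $b\in\mathcal C$ with $b_0=s$. The vectors $T\Phi$ and $U^bT\Phi$ purify $\tau_0$ and $\tau_s$. By Lemma 5(a), there is a unitary $A$ on the index register and $E^J$ such that
$$L=T^\dagger(U^b\otimes A)T=\frac1{|\mathcal C^0|}\sum_{c,c'\in\mathcal C^0}U^{b+c-c'}\otimes\langle c'|A|c\rangle$$
has the required expectation.

(c) Let $\hat L=\begin{pmatrix}0&L\\L^\dagger&0\end{pmatrix}$, so that $\varepsilon(L)=\|(I-\hat L)(\Phi\oplus\Phi)\|^2$. The function $f(y)=\max(-1,\min(1,y))$ agrees with an odd real polynomial on the spectrum of $\hat L$. Hence $f(\hat L)=\widehat{L'}$ for a shift operator $L'$ with $\|L'\|\le1$. Since $|1-f(y)|\le|1-y|$, the cost does not increase. ∎

### B. Averaging and hypercontractivity

Decompose vectors of $\mathcal K^{\otimes J}$ orthogonally as $e=\sum_{S\subseteq J}e_S$, where $e_S\in(\phi^\perp)^{\otimes S}\otimes\phi^{\otimes J\setminus S}$. The group $\mathrm{GL}_m(\mathbb F_p)$ permutes the tensor factors and fixes $\Phi$. For $\pi$ uniform in this group, $\Pi=\mathbb E[\pi]$ is an orthogonal projector.

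**Lemma 9.** *Let $V\subseteq\mathbb F_p^m$ be a subspace of codimension $j$, and suppose $e_S=0$ unless $S\subseteq V$. Then*
$$\|\Pi e\|^2\le\sum_S(|S|+1)^{-j}\|e_S\|^2 .$$

*Proof.* We have $\|\Pi e\|^2=\mathbb E\sum_S\langle e_{\pi S}|\pi e_S\rangle$. A term vanishes unless both $S$ and $\pi S$ lie in $V$, and its modulus is at most $\frac12(\|e_S\|^2+\|e_{\pi S}\|^2)$. Since $\pi^{-1}$ is also uniform,
$$\|\Pi e\|^2\le\sum_S\mathbb P[\pi S\subseteq V]\,\|e_S\|^2 .$$
If $S$ spans a space of dimension $a$, then $\mathbb P[\pi S\subseteq V]\le p^{-ja}$. Also $p^a\ge|S|+1$, because $0\notin S$. ∎

**Lemma 10.** *There is a constant $\Gamma$, depending only on the channel, with the following property. If $g_S=0$ whenever $|S|>k$, then $g=G\Phi$ for an operator $G$ on $B^J$ that commutes with every $U^x$ and satisfies*
$$\|G^\dagger G\Phi\|\le\Gamma^k\|g\|^2 .$$

*Proof.* Extend $\phi_0=\phi$ to an orthonormal basis $\phi_0,\dots,\phi_{D-1}$ of $\mathcal K$. By Lemma 1(a), $\phi_i=G_i\phi$ with $G_i$ commuting with $U$, and we take $G_0=I$. Let $b=\max_i\|G_i\|$. Expand $g=\sum_\alpha g_\alpha\bigotimes_j\phi_{\alpha_j}$ and put $G=\sum_\alpha g_\alpha\bigotimes_jG_{\alpha_j}$.

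Let $\xi_j$ be independent copies of a variable $\xi$ that equals $2$ with probability $1/3$ and $-1$ otherwise. Then $\mathbb E[\xi]=0$, and $\mathbb E[\xi^i]\ge1$ for $i=2,3,4$.

Expand $\langle\Phi|G^\dagger GG^\dagger G|\Phi\rangle$ over four multi-indices. Each term factorizes over positions. A position where exactly one of the four indices is nonzero contributes zero, since $\langle\phi|G_i|\phi\rangle=0$ for $i\ne0$. In general, a position with $i$ nonzero indices therefore contributes a factor of modulus at most $b^i\,\mathbb E[\xi^i]$. Consequently
$$\|G^\dagger G\Phi\|^2\le\mathbb E[f^4],\qquad f=\sum_Sb^{|S|}\Big(\sum_{\operatorname{supp}\alpha=S}|g_\alpha|\Big)\prod_{j\in S}\xi_j .$$
By Cauchy–Schwarz, $\mathbb E[f^2]\le(2b^2D)^k\|g\|^2$. Lemma 6 gives the claim with $\Gamma=11b^2D$. ∎

### C. Reducing the cost

Let $\mathcal C=\mathrm{RM}(r,m)$, and write $\mathcal C^{(j)}=\mathrm{RM}(r-j(p-1),m-j)$. By facts 1 and 3 of Section III, a shift operator $L$ for $\mathcal C^{(i+j)}$, extended by the identity, is a shift operator for $\mathcal C^{(i)}$. So is its *lift* $\bar L=\mathbb E[\pi L\pi^{-1}]$, where $\pi$ is uniform in $\mathrm{GL}_{m-i}(\mathbb F_p)$. Moreover,
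$$\bar L\Phi=\Pi L\Phi,\qquad\bar L^\dagger\Phi=\Pi L^\dagger\Phi.\tag{5}$$

Set $\ell=\lfloor\beta\sqrt m\rfloor$. Passing from $\mathcal C$ to $\mathcal C^{(2\ell)}$ lowers the parameter $z$ of Section III by $\beta(p-1)$. We can therefore fix $\beta>0$ such that the rate of $\mathcal C^{(2\ell)}$ exceeds $(R+\chi)/2$ for large $m$.

*Step 1: a constant overlap.* Send a uniform codeword $X^{n'}$ of $\mathcal C^{(2\ell)}$, whose length is $n'=p^{m-2\ell}$. We have $\mathbb I(X^{n'};B^{n'})\le n'\chi$. Strong subadditivity and translation invariance then give
$$\tfrac12n'(R-\chi)\le\mathbb H(X^{n'}|B^{n'})\le\sum_j\mathbb H(X_j|B^{n'})\le n'\,\mathbb H(X_0|B^J).$$
By Fano's inequality, the probability of error in guessing $X_0$ from $B^J$ is bounded away from zero. Lemma 5(b) and symmetry yield some $s\ne0$ with $f=F(\tau_0,\tau_s)\ge f_0$, where $f_0>0$ does not depend on $m$. We use this $s$ from now on.

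*Step 2: a small cost.* Take $L$ for $\mathcal C^{(2\ell)}$ from Lemma 8(b). The vectors $(L-f)\Phi$ and $(L^\dagger-f)\Phi$ are orthogonal to $\Phi$ and have norm at most one. Lift $L/f$ to $\mathcal C^{(\ell)}$. By (5) and Lemma 9 with codimension $\ell$, the result has cost at most $2^{1-\ell}/f_0^2$.

*Step 3: a faster decay.* Let $L$ be a shift operator for $\mathcal C^{(j+1)}$ with cost $\varepsilon\le2^{1-\ell}/f_0^2$. By Lemma 8(c), we may assume $\|L\|\le1$. Apply one Newton step toward a $p$th root of unity:
$$L'=\frac{(p+1)L-L^{p+1}}p .$$
This is again a shift operator. With $Y=I-L$ and $K=\frac1p\sum_{i=0}^{p-1}(p-i)L^i$, we have
$$I-L'=YKY,\qquad\|Y\|\le2,\qquad\|K\|\le p .$$
Thus $e=(I-L')\Phi$ satisfies $\|e\|^2\le4p^2\varepsilon$.

Let $g=\sum_{|S|\le k}e_S$, and take $G$ from Lemma 10. Both $G$ and $G^\dagger$ commute with $Y$ and $Y^\dagger$, since they act on $B^J$ and commute with every $U^c$. Hence
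$$\|g\|^2=\langle Y^\dagger G\Phi|KY\Phi\rangle\le p\sqrt\varepsilon\,\|Y^\dagger G\Phi\|,$$
$$\|Y^\dagger G\Phi\|^2=\langle G^\dagger G\Phi|YY^\dagger\Phi\rangle\le2\sqrt\varepsilon\,\Gamma^k\|g\|^2 .$$
Together these give $\|g\|^2\le2p^2\Gamma^k\varepsilon^{3/2}$.

Now lift $L'$ to $\mathcal C^{(j)}$. Lemma 9 with codimension one gives $\|\Pi e\|^2\le\|g\|^2+\|e\|^2/k$. The same bounds hold with $L^\dagger$ in place of $L$. By (5), the lift has cost at most
$$4p^2\varepsilon\Big(\Gamma^k\sqrt\varepsilon+\frac2k\Big).$$
Choose $k=\lceil m^{1/4}\rceil$. For large $m$ we have $\Gamma^k\sqrt\varepsilon\le1/k$, so the new cost is at most $m^{-1/5}\varepsilon$. Starting from Step 2 and repeating this $\ell$ times, we obtain a shift operator for $\mathcal C$ with cost at most $m^{-\ell/5}$.

*Step 4: from one symbol to the block.* Consider the code $\mathcal C$ itself. By symmetry, $\|\tau_x-\tau_{x+s}\|_1$ does not depend on $x$. Since $s$ generates $\mathbb F_p$, Lemma 8(a) gives $\|\tau_x-\tau_y\|_1=O(m^{-\ell/10})$ for all $x,y$. Lemma 5(c) then gives $\mathbb I(X_0;B^J)=O(m^{-\ell/20})$.

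Every single-position marginal of $\rho_{\mathcal C}$ is $\sigma$. The chain rule, data processing, and translation invariance yield
$$\mathbb D(\rho_{\mathcal C}\|\sigma^{\otimes n})=\sum_j\mathbb I(B_j;B_{<j})\le n\,\mathbb I(X_0;B^J)=O(n\,m^{-\ell/20}).$$
By Lemma 5(a), Lemma 2 holds with $\gamma=\beta/21$. ∎

## Appendix D: Proof of Lemma 3

We again drop the tildes, and now write $\Phi=\phi^{\otimes n}$. Call a vector $y$ *$a$-dominated* if
$$\langle y|M|y\rangle\le a^2\operatorname{tr}\sigma^{\otimes n}M$$
for every positive $\mathcal C$-invariant $M$ on $B^{\otimes n}$. Since $\langle y|M|y\rangle^{1/2}$ is a seminorm in $y$, domination constants add when vectors are added.

*A dominated vector that overlaps $\Phi$.* The isometry $y\mapsto|\mathcal C|^{-1/2}\sum_{c\in\mathcal C}|c\rangle\otimes U^cy$ maps $\Phi$ to a purification of $\rho_{\mathcal C}$. Compose it with the isometry of Lemma 5(a). We obtain an isometry $T$ and a purification $\Xi$ of $\sigma^{\otimes n}$ with
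$$\langle\Xi|T\Phi\rangle=f=F(\rho_{\mathcal C},\sigma^{\otimes n})\ge e^{-t},$$
and $MT=TM$ for every $\mathcal C$-invariant $M$. The vector $v_0=T^\dagger\Xi$ has norm at most one and overlap $f$ with $\Phi$. It is $1$-dominated, because $\|M^{1/2}v_0\|=\|T^\dagger M^{1/2}\Xi\|\le\|M^{1/2}\Xi\|$.

*Projecting one position.* Let $P_j=|\phi\rangle\langle\phi|$ act at position $j$. We claim that $P_jy$ is $a\sqrt p$-dominated whenever $y$ is $a$-dominated. Given a positive invariant $M$, let $M'=I_j\otimes\operatorname{tr}_j(\sigma_jM)$, where $\sigma_j$ is $\sigma$ at position $j$. This operator is positive and invariant, commutes with $P_j$, and has the same mean as $M$ under $\sigma^{\otimes n}$. Since $\rho\le p\sigma$,
$$\langle P_jy|M|P_jy\rangle\le p\,\langle P_jy|M'|P_jy\rangle\le p\,\langle y|M'|y\rangle\le pa^2\operatorname{tr}\sigma^{\otimes n}M .$$

*Restoring $\Phi$.* The operator $N=\sum_j(I-P_j)$ has spectrum in $\{0,\dots,n\}$, and its kernel is spanned by $\Phi$. Let $q$ be the polynomial of Lemma 7, let $k$ be its degree, and set $v=q(N)v_0/f$. Then $\|v-\Phi\|\le e^{-2t}/f\le e^{-t}$.

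Write $q(n-x)=\sum_{i\le k}a_i\binom xi$. The coefficient $a_i$ is an $i$th finite difference of values bounded by one, so $|a_i|\le2^i$. Since the $P_j$ are commuting projectors,
$$q(N)=\sum_{|S|\le k}a_{|S|}\prod_{j\in S}P_j .$$
Therefore $v$ is dominated with constant
$$e^t\sum_{i\le k}\binom ni(2\sqrt p)^i\le e^t(3pn)^k\le\Lambda .$$

*Conclusion.* Let $\nu$ be the average over $c\in\mathcal C$ of $U^c(\operatorname{tr}_{E^n}|v\rangle\langle v|)U^{-c}$. The projector onto the positive part of $\nu-\Lambda^2\sigma^{\otimes n}$ is $\mathcal C$-invariant, so domination forces $\nu\le\Lambda^2\sigma^{\otimes n}$. Hence $\nu=(\sigma^{\otimes n})^{1/2}Y(\sigma^{\otimes n})^{1/2}$ with $0\le Y\le\Lambda^2I$. For every $\mathcal C$-invariant $A$,
$$|\langle v|A|v\rangle|=|\operatorname{tr}\nu A|=|\langle Y,A\rangle_\sigma|\le\Lambda^2\|A\|_\sigma .\qquad∎$$

## Appendix E: Proof of Lemma 4

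Write $\mathcal C^\perp=\mathrm{RM}(r,m)$, where $r=(p-1)m/2+O(\sqrt m)$, and let $d=d(\mathcal C^\perp)$. We show that the number of words of weight $w$ is $e^{o(w)}$, uniformly for $d\le w\le w_0$.

Let $a$ be the largest integer with $p^aw\le n/4$. Then
$$a\ge\sqrt m(\ln m)^{3/4}-2,\qquad p^{m-a}<4pw .$$
For a word $u$ of weight $w$ and a subspace $V$ of dimension $a$, define $u_V(x)=\sum_{y\in V}u(x+y)$. If $V$ is uniformly random, then for each $x$,
$$\mathbb P[u_V(x)\ne u(x)]\le w\,\frac{p^a-1}{n-1}\le\frac14 .$$
Draw $k=\lceil8\ln n\rceil+1$ independent subspaces. By Hoeffding's inequality, the probability that at least half of them give a wrong value at $x$ is at most $e^{-k/8}<1/n$. Hence $u$ is the pointwise majority of $k$ words of the form $u_V$.

Choose coordinates in which $V$ is spanned by the first $a$ basis vectors. A monomial with all exponents below $p$ sums to zero over $V$ unless it contains each of the first $a$ variables to the power $p-1$. Thus $u_V$ is specified by $V$ and by a word of $\mathrm{RM}(r-a(p-1),m-a)$.

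For large $m$, the order of this code is at most $(p-1)\big(\frac{m-a}2-\frac a4\big)$. By fact 4 of Section III and Hoeffding's inequality, its rate is at most $e^{-a^2/(8m)}=o(1/m)$. There are at most $p^{m^2}$ subspaces. The base-$p$ logarithm of the number of words of weight $w$ is therefore at most
$$k\big(m^2+4pw\,e^{-a^2/(8m)}\big)=o(w),$$
where we used $k=O(m)$ and $w\ge d=p^{m/2+O(\sqrt m)}$. For large $m$, the sum in the lemma is then at most $\sum_{w\ge d}\lambda^{3w/4}\le\lambda^{d/2}$. ∎
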